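\documentclass[12pt,final]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[utf8]{inputenc}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\tls}{{\rm t}_{\textsc{ls}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Var}{{\mathrm{Var}}}
\newcommand{\Ent}{{\mathrm{Ent}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\title{A volume-independent LSI for weakly interacting\\ quantum spin systems}
\author{Claude}
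\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We show that the Gibbs state of a quantum spin system with weak $k$-body interactions satisfies a log-Sobolev inequality (LSI) whose constant does not depend on the number of sites. The interaction terms need not commute and no geometry is assumed. In particular, the result covers all local Hamiltonians at high temperature, which settles a problem going back to Majewski, Olkiewicz and Zegarli\'nski. As applications, we prove that the Gibbs sampler of Chen, Kastoryano and Gily\'en is hypercontractive uniformly in the volume, and that it mixes in relative error in logarithmic time. The proof applies a single-site regularization, loosely analogous to the trick of Salez, Tikhomirov and Youssef, to the gradient of an extremizer.
\end{abstract}
\tableofcontents

\section{Introduction}
A classical spin system at high temperature satisfies a \emph{log-Sobolev inequality} (LSI) with a constant that does not depend on the volume \cite{Z,SZ}. Equivalently, its Glauber dynamics is uniformly \emph{hypercontractive}. This is stronger than the \emph{modified log-Sobolev inequality} (MLSI) and the \emph{Poincar\'e inequality} (PI), and it gives convergence to equilibrium in the uniform norm. In the 1990s, Majewski, Olkiewicz and Zegarli\'nski \cite{MZ,OZ} set out to extend this theory to quantum spin systems. Much has since been learned about the quantum PI and MLSI, but the LSI has remained out of reach for general interactions. The purpose of this paper is to prove it.

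\subsection{Setup}
We consider a set $V$ of $n$ sites, each carrying a copy of $\dC^q$, and we let $\cM$ be the algebra of matrices on $(\dC^q)^{\otimes V}$. The operator norm is denoted by $\|\cdot\|$, and the Hilbert--Schmidt norm and scalar product by $|\cdot|$ and $\langle\cdot,\cdot\rangle$. The \emph{Gibbs state} is the density matrix
\begin{eqnarray}
\label{def:sigma}
\sigma \ := \ e^{-H}, & \textrm{ where } & H \ := \ \sum_{i\in V}H_i+\sum_{S\subseteq V,\ 1\le |S|\le k}W_S+\log Z.
\end{eqnarray}
Here $\sigma_i:=e^{-H_i}$ is a density matrix on the site $i$, the \emph{interaction} $W_S$ is a Hermitian matrix supported on $S$, and $Z$ is a normalizing constant. Besides $k$, two parameters will matter:
\begin{eqnarray}
\label{def:pJ}
p \ := \ \min_{i\in V}\lambda_{\min}(\sigma_i) & \textrm{ and } & J \ := \ \max_{i\in V}\sum_{S\ni i}\|W_S\|.
\end{eqnarray}
Note that $q\le 1/p$. A $k$-body Hamiltonian of bounded strength per site, taken at inverse temperature $\beta$, fits into this framework with $\sigma_i=I/q$, $p=1/q$ and $J=O(\beta)$.

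For $r\in[1,\infty]$, we let $\|X\|_r$ be the Schatten $r$-norm of $\sigma^{1/2r}X\sigma^{1/2r}$. The \emph{variance} and \emph{entropy} of $X\in\cM$ are $\Var(X):=\|X-\tr(\sigma X)I\|_2^2$ and
\begin{eqnarray*}
\Ent(X) \ := \ \frac{D(\psi\psi^*)+D(\psi^*\psi)}{2}, & \textrm{ where } & \psi \ := \ \sigma^{1/4}X\sigma^{1/4}
\end{eqnarray*}
and $D(\rho):=\tr\rho(\log\rho-\log\sigma)-\tr\rho\log\tr\rho$. When $X\ge 0$ and $\|X\|_2=1$, this is the relative entropy of the state $\psi^2$ with respect to $\sigma$.

At each site $i$, fix a basis $\cA_i$ of Hermitian $q\times q$ matrices with $\tr(AB)={\bf 1}_{A=B}/q$. For qubits, one can take half the Pauli matrices. Writing $\cA$ for the disjoint union of the $\cA_i$, we define the \emph{Dirichlet form}
\begin{eqnarray*}
\cE(X) \ := \ \sum_{i\in V}\cE_i(X), & \textrm{ where } & \cE_i(X) \ := \ \sum_{A\in\cA_i}\left\|[A,X]\right\|_2^2.
\end{eqnarray*}
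It does not depend on the choice of the bases, and we will see in Section \ref{sec:samplers} that it bounds from below the Dirichlet forms of the standard thermalizing dynamics. The inequalities of interest are
\[
\label{LSI}\tag{LSI}
\Ent(X)\ \le\ t\,\cE(X);
\]
\[
\label{PI}\tag{PI}
\Var(X)\ \le\ t\,\cE(X),
\]
for all $X\in\cM$. The following problem originates in \cite{MZ,OZ}, and was taken up again in \cite{KT,TPK,KB}.
\begin{question}\label{q}
Do interacting quantum spin systems at high temperature satisfy a log-Sobolev inequality with a constant independent of $n$?
\end{question}
To our knowledge, positive answers are confined to models with a product or free structure: independent sites \cite{MO,King,TPK,BDR}, free fermions \cite{CL,TPK} and graph states \cite{TPK}. Even the product case is still being refined \cite{DGOYZ}. For general interactions, the available estimate comes from the spectral gap \cite{OZ,TPK} and gives $t=O(\log\|\sigma^{-1}\|)=O(n)$.

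The obstacle is well identified. Classical proofs condition on part of the system and use the LSI in the rest, but the conditional LSI is \emph{false} as soon as one conditions on a quantum system \cite{BR,GJLL}. For this reason, recent work has concentrated on weaker statements. These include the spectral gap \cite{KB,RFA1}, rapid mixing in trace distance \cite{RFA2,BLMT,SMBB}, and the MLSI, both for commuting models \cite{KACR,QD} and for non-commuting chains \cite{CPS,GGW}.

\subsection{Main result}
We answer Question \ref{q} in the affirmative.
\begin{theorem}[LSI for weak interactions]\label{th:main}
There are constants $J_0,t\in(0,\infty)$, depending only on $p$ and $k$, such that (\ref{LSI}) and (\ref{PI}) hold with constant $t$ whenever $J\le J_0$.
\end{theorem}
The new assertion is (\ref{LSI}); the proof yields (\ref{PI}) along the way. Since only the total strength $J$ per site is constrained, the theorem applies to lattices of any dimension, to arbitrary graphs, and to long-range or mean-field interactions. Since $p$ is arbitrary, it also covers weakly coupled systems at any fixed positive temperature. Some smallness assumption is necessary, because of phase transitions. We have not tried to optimize $J_0$, and strongly coupled one-dimensional chains are not covered.

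Our argument has a parallel in the work of Salez, Tikhomirov and Youssef \cite{STY}, which builds on \cite{TY}. They compensate for the missing chain rule of a Markov chain by \emph{regularizing} the observable, and they check that this affects neither the Dirichlet form nor the entropy very much. The price is the logarithm of the inverse of the smallest transition probability. For a spin system this would be of order $\log n$. We use a different regularization, at a single site, whose price is $\log(1/p)$ with $p$ as in (\ref{def:pJ}), and we apply it not to the observable but to its gradient. No conditional LSI is ever used.

\subsection{Application to Gibbs samplers}\label{sec:samplers}
A \emph{Gibbs sampler} is a semigroup $P_t=e^{t\cL}$ of unital completely positive maps on $\cM$ that are self-adjoint for the scalar product associated with $\|\cdot\|_2$ (KMS symmetry). We write $\cE_\cL$ for the quadratic form of $-\cL$, and $\tls$ for the best constant in (\ref{LSI}) with $\cE_\cL$ in place of $\cE$.

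Let $\alpha_t(X):=e^{iHt}Xe^{-iHt}$. We call a complex measure $\mu$ on $\dR$ a \emph{filter} if $\int e^{a|t|}|\mu|(dt)<\infty$ for some $a>0$, and if $\hat\mu(\nu):=\int e^{i\nu t}\mu(dt)$ does not vanish for $|\nu|\le\log(1/p)$. We will consider samplers such that, for all $X\in\cM$,
\begin{eqnarray}
\label{filter}
\cE_\cL(X) \ \ge \ \sum_{A\in\cA}\left\|[A^\mu,X]\right\|_2^2, & \textrm{ where } & A^\mu \ := \ \int\alpha_t(A)\,\mu(dt).
\end{eqnarray}
The main example is the sampler of Chen, Kastoryano and Gily\'en \cite{CKG} with single-site jumps. Its Dirichlet form is known \cite{RFA1,CR} to be
\begin{eqnarray*}
\cE_\cL(X) \ = \ \sum_{A\in\cA}\iint \left\|[\alpha_t(A^\omega),X]\right\|_2^2\,\frac{h(\omega)\,d\omega\,dt}{\cosh(2\pi t)}, & & A^\omega \ := \ \int f(s)e^{-i\omega s}\alpha_s(A)\,ds,
\end{eqnarray*}
where $f$ is a fixed centered Gaussian and $h$ is a fixed positive integrable weight. By Cauchy--Schwarz, (\ref{filter}) holds with $\mu$ proportional to the convolution of $1/\cosh(2\pi t)$ with $f(t)\int h(\omega)e^{-i\omega t}d\omega$. This measure has exponential tails and a positive Fourier transform, so it is a filter.

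We show in Lemma \ref{lm:time} below that (\ref{filter}) forces $\cE_\cL\ge c\,\cE$ when $J$ is small. Theorem \ref{th:main} therefore has the following consequence.
\begin{corollary}[LSI for Gibbs samplers]\label{co:samplers}
Let $\mu$ be a filter. There are constants $J_1,C\in(0,\infty)$, depending only on $p,k,\mu$, such that if $J\le J_1$, then every Gibbs sampler satisfying (\ref{filter}) has $\tls\le C$ and spectral gap at least $1/C$.
\end{corollary}

\subsection{Application to uniform mixing}
Write $\rho_t$ for the state at time $t$ of a sampler started from the state $\rho_0$.
\begin{corollary}[Hypercontractivity and uniform mixing]\label{co:mixing}
In the setting of Corollary \ref{co:samplers},
\begin{eqnarray}
\label{hyper}
\|P_tX\|_{r(t)} \ \le \ \|X\|_2, & \textrm{ where } & r(t) \ := \ 2e^{2t/\tls},
\end{eqnarray}
for all $X\in\cM$ and $t\ge 0$. Moreover, there is $C'=C'(p,k,\mu)$ such that for all $\rho_0$, all $\varepsilon\in(0,1/2)$ and all $t\ge C'\log(n/\varepsilon)$,
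\begin{eqnarray*}
(1-\varepsilon)\sigma \ \le & \rho_t & \le \ (1+\varepsilon)\sigma.
\end{eqnarray*}
\end{corollary}
For this notion of convergence, a constant spectral gap only gives a mixing time $O(n)$, while the logarithmic bounds of \cite{RFA2,BLMT,SMBB} concern the weaker trace distance. The order $\log n$ is already optimal for independent sites.
\begin{proof}
The usual passage from the LSI to (\ref{hyper}) requires an $L_p$-regularity assumption \cite{OZ}, which we bypass by interpolation. The map $(t,r,X)\mapsto\log\|P_tX\|_r$ is $C^1$ for $r>1$ and $X\ne0$. At $t=0$, $r=2$ and $\|X\|_2=1$, its derivatives in $t$ and $r$ are $-\cE_\cL(X)$ and $\Ent(X)/4$. Hence $\|P_s\|_{2\to 2(1+2s/\tls)}\le 1+o(s)$ as $s\to0$. Since $\|P_s\|_{\infty\to\infty}=1$, the Riesz--Thorin theorem for the norms $\|\cdot\|_r$ (see \cite{Beigi}) gives
\begin{eqnarray*}
\|P_s\|_{r\to r(1+2s/\tls)} & \le & 1+o(s),
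\end{eqnarray*}
uniformly in $r\ge2$. Composing $t/s$ such bounds and letting $s\to0$ proves (\ref{hyper}).

Next, we have $\|X\|_\infty\le\|\sigma^{-1}\|^{1/r}\|X\|_r$ and $\log\|\sigma^{-1}\|\le n(\log(1/p)+2J)$. Thus $\|P_s\|_{2\to\infty}\le e$ for some $s=O(\log 2n)$, and $\|P_s\|_{1\to2}\le e$ by duality. The matrix $X:=\sigma^{-1/2}\rho_0\sigma^{-1/2}$ has $\|X\|_1=1$, so the spectral gap yields $\|P_{2s+u}X-I\|_\infty\le e^{2-u/C}$ for all $u\ge 0$. It remains to recall that $\rho_t=\sigma^{1/2}(P_tX)\sigma^{1/2}$, by KMS symmetry.
\end{proof}

\section{Proof of the main result}
From now on, $c$ and $C$ denote positive constants that depend only on $p,k$ and may change from line to line, and $J$ is assumed to be small enough in terms of $p,k$.

\subsection{Regularizing one site at a time}
It is convenient to work with $\psi=\sigma^{1/4}X\sigma^{1/4}$, so that $\|X\|_2=|\psi|$. We will write $\cE(\psi)$, $\cE_i(\psi)$ and $\Ent(\psi)$ for $\cE(X)$, $\cE_i(X)$ and $\Ent(X)$. In this picture, the commutator $X\mapsto[B,X]$ becomes
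\begin{eqnarray*}
\delta_B\psi & := & \sigma^{1/4}B\sigma^{-1/4}\,\psi-\psi\,\sigma^{-1/4}B\sigma^{1/4}.
\end{eqnarray*}
Using $\dagger$ for the adjoint with respect to $\langle\cdot,\cdot\rangle$, we have $\cE_i(\psi)=\langle\psi,K_i\psi\rangle$ and $\cE(\psi)=\langle\psi,K\psi\rangle$, where
\begin{eqnarray*}
K_i \ := \ \sum_{A\in\cA_i}\delta_A^\dagger\delta_A & \textrm{ and } & K \ := \ \sum_{i\in V}K_i.
\end{eqnarray*}
The kernel of $K$ is spanned by $\sigma^{1/2}$. Denoting by $(s_x)$ the singular values of $\psi$, we also set
\begin{eqnarray*}
\cH\psi:=\frac{H\psi+\psi H}{2},\qquad \cS(\psi):=-\sum_xs_x^2\log\frac{s_x^2}{|\psi|^2},\qquad G(\psi):=\psi\log(\psi^*\psi)+\cH\psi,
\end{eqnarray*}
with the convention $0\log0=0$. Then
\begin{eqnarray}
\label{ent}
\Ent(\psi) & = & \langle\psi,\cH\psi\rangle-\cS(\psi).
\end{eqnarray}
The matrix $G(\psi)$ plays the role of $g\log g^2$. For a diffusion, $\nabla(g\log g^2)$ would be given by the chain rule. Our substitute is the following inequality.
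\begin{proposition}[Approximate chain rule]\label{pr:chain}
If $|\psi|=1$, then
\begin{eqnarray*}
\sum_{A\in\cA}\Rea\langle\delta_A\psi,\delta_AG(\psi)\rangle & \le & \sum_{A\in\cA}\Ent(\delta_A\psi)+C\cE(\psi).
\end{eqnarray*}
\end{proposition}
To exploit it, we regularize $\delta_A\psi$ at the site of $A$. Given $\varphi\in\cM$ and $i\in V$, write $\varphi=\sum_{x,y=1}^qe_{xy}\otimes\varphi_{xy}$, where the $e_{xy}$ are the matrix units at the site $i$, and define
\begin{eqnarray*}
R_i^{xy}\varphi & := & \sigma_i^{1/2}\otimes\varphi_{xy}.
\end{eqnarray*}
Each of these $q^2$ matrices is in the single-site equilibrium at $i$, and $\sum_{x,y}|R_i^{xy}\varphi|^2=|\varphi|^2$. As in \cite{STY}, we need to know what this operation does to Dirichlet forms and to entropies.
\begin{proposition}[Comparison of Dirichlet forms]\label{pr:dirichlet}
For all $\psi\in\cM$,
\begin{eqnarray*}
\sum_{i\in V}\sum_{A\in\cA_i}\sum_{x,y}\cE\left(R_i^{xy}\delta_A\psi\right) & \le & |K\psi|^2-c\,\cE(\psi).
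\end{eqnarray*}
\end{proposition}
\begin{proposition}[Comparison of entropies]\label{pr:entropy}
For all $\varphi\in\cM$ and $i\in V$,
\begin{eqnarray*}
\Ent(\varphi) & \le & \sum_{x,y}\Ent\left(R_i^{xy}\varphi\right)+\left(\log\frac1p+2J\right)|\varphi|^2.
\end{eqnarray*}
\end{proposition}
We combine these estimates at an extremizer. This way of proving an LSI is due to Rothaus \cite{Rothaus} for diffusions, and was adapted to Markov chains by Salez and Youssef \cite{SY}.
\begin{proof}[Proof of Theorem \ref{th:main}]
Proposition \ref{pr:dirichlet} implies $K^2\ge cK$, which is (\ref{PI}). To prove (\ref{LSI}), fix $\gamma>0$, let $\psi$ maximize $\gamma\Ent-\cE$ on the unit sphere, and call $\theta$ the maximum. By homogeneity,
\begin{eqnarray}
\label{defective}
\forall\varphi\in\cM,\qquad\gamma\Ent(\varphi) & \le & \cE(\varphi)+\theta|\varphi|^2.
\end{eqnarray}
Since $s\mapsto s^2\log s^2$ is $C^1$ on $\dR$, the map $\psi\mapsto\sum_xs_x^2\log s_x^2$ is $C^1$, with gradient $2\psi\log(\psi^*\psi)+2\psi$. The Euler--Lagrange equation thus reads
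\begin{eqnarray*}
\gamma G(\psi) & = & K\psi+\theta\psi,
\end{eqnarray*}
where the multiplier is identified by pairing with $\psi$. Let us now pair this equation with $K\psi$, and use successively Proposition \ref{pr:chain}, Proposition \ref{pr:entropy}, the inequality (\ref{defective}) and Proposition \ref{pr:dirichlet}:
\begin{eqnarray*}
|K\psi|^2+\theta\cE(\psi) & = & \gamma\sum_{A\in\cA}\Rea\langle\delta_A\psi,\delta_AG(\psi)\rangle\\
& \le & \gamma\sum_{i\in V}\sum_{A\in\cA_i}\sum_{x,y}\Ent\left(R_i^{xy}\delta_A\psi\right)+C\gamma\cE(\psi)\\
& \le & |K\psi|^2+\theta\cE(\psi)-(c-C\gamma)\cE(\psi).
\end{eqnarray*}
With $\gamma:=c/(2C)$, this forces $\cE(\psi)=0$. Then $\psi$ is a multiple of $\sigma^{1/2}$, so $\Ent(\psi)=0$ and $\theta=0$. Hence (\ref{defective}) is (\ref{LSI}) with $t=1/\gamma$.
\end{proof}

\subsection{Locality estimates}
We first record some consequences of the standard commutator expansion. Say that a family $(B_i)_{i\in V}$ is $\eta$-\emph{local} if one can write $B_i=\sum_{T\ne\emptyset}B_{i,T}$, with $B_{i,T}$ supported on $T\subseteq V$ and
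\begin{eqnarray}
\label{def:local}
\max_{i\in V}\sum_T|T|\,\|B_{i,T}\| \ \le \ \eta, & & \max_{j\in V}\sum_{i\in V}\sum_{T\ni j}\|B_{i,T}\| \ \le \ \eta.
\end{eqnarray}
If only sets with $|T|\le 2k$ are used, we say that the family is \emph{strictly} $\eta$-local. Let $W:=\sum_SW_S$ and $H^0:=\sum_iH_i$.
\begin{lemma}\label{lm:local}
For each $i\in V$, let $A_i$ be supported on $\{i\}$ with $\|A_i\|\le1$. Let $z=\pm1/4$.
\begin{enumerate}[(i)]
\item If $B$ is supported on at most $2k$ sites, then $\|\sigma^zB\sigma^{-z}\|\le C\|B\|$.
\item The family $\sigma^zA_i\sigma^{-z}-\sigma_i^zA_i\sigma_i^{-z}$ is $CJ$-local.
\item The family $[W,A_i]$ is strictly $CJ$-local, and $[H,[H,A_i]]$ is strictly $C$-local.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{chain} from $T_0\subseteq V$ is a sequence $(S_1,\ldots,S_m)$ in which each $S_\ell$ meets $T_{\ell-1}$, where $T_\ell:=T_0\cup S_1\cup\dots\cup S_\ell$. Its \emph{weight} is $\prod_\ell\|W_{S_\ell}\|$. If $|T_0|\le2k$, then $|T_{\ell-1}|\le k(\ell+1)$, so the chains of length $m$ from $T_0$ have total weight at most $(m+1)!(kJ)^m$.

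Next, let $u_m$ be the maximum over $j\in V$ of the total weight of the chains of length $m$ that start from some singleton and satisfy $j\in T_m$. In such a chain, either $j\in T_{m-1}$, or $S_m$ contains both $j$ and a site of $T_{m-1}$. Hence $u_m\le(kmJ+kJ)u_{m-1}$, and again $u_m\le(m+1)!(kJ)^m$.

These two bounds with $m=1$ give the first half of (iii). The second half is the case $m=2$, with the $H_i$ counted as interactions. For (i) and (ii), set $B(s):=e^{-sH^0}Be^{sH^0}$. If $B$ is supported on $S$ and $|s|\le1/4$, then $B(s)$ is supported on $S$ and $\|B(s)\|\le p^{-|S|/4}\|B\|$. Dyson's formula reads
\begin{eqnarray*}
\sigma^zB\sigma^{-z} & = & B(z)+\sum_{m\ge1}(-1)^m\int_0^zds_1\cdots\int_0^{s_{m-1}}ds_m\,[W(s_m),\ldots[W(s_1),B(z)]].
\end{eqnarray*}
When $W$ is expanded, only chains from the support of $B$ contribute. Each of them produces a matrix supported on $T_m$, whose norm is at most $C^m\|B\|/m!$ times its weight. Both claims follow, since $\sum_{m\ge1}(m+1)^2(CJ)^m=O(J)$.
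\end{proof}
Let $E_i$ be the normalized partial trace over the site $i$, seen as a map from $\cM$ to itself. Our normalization of $\cA_i$ gives $\|A\|\le 1$ and $E_iX=\sum_{A\in\cA_i}AXA$, hence $X-E_iX=\sum_{A\in\cA_i}A[A,X]$. By Lemma \ref{lm:local}(i), left and right multiplication by a matrix $B$ supported on at most $2k$ sites have norm at most $C\|B\|$ for $\|\cdot\|_2$. Therefore,
\begin{eqnarray}
\label{single}
\|E_iX\|_2 \ \le \ C\|X\|_2 & \textrm{ and } & \|X-E_iX\|_2^2 \ \le \ C\cE_i(X).
\end{eqnarray}
\begin{lemma}\label{lm:gradient}
If $(B_i)$ is strictly $\eta$-local, then $\sum_i\|[B_i,X]\|_2^2\le C\eta^2\cE(X)$.
\end{lemma}
\begin{proof}
The matrix $B_{i,T}$ commutes with $(\prod_{j\in T}E_j)X$. By telescoping and (\ref{single}), we get $\|[B_{i,T},X]\|_2\le C\|B_{i,T}\|\sum_{j\in T}\cE_j(X)^{1/2}$. Cauchy--Schwarz and the first bound in (\ref{def:local}) then give
\begin{eqnarray*}
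\|[B_i,X]\|_2^2 & \le & C\eta\sum_T\|B_{i,T}\|\sum_{j\in T}\cE_j(X).
\end{eqnarray*}
Now sum over $i$ and use the second bound in (\ref{def:local}).
\end{proof}
The next lemma is needed for Proposition \ref{pr:chain}. It also supplies the comparison used in Corollary \ref{co:samplers}.
\begin{lemma}\label{lm:time}
We have $\cE(\alpha_tX)\le e^{CJ|t|}\cE(X)$ for all $t\in\dR$. Moreover, if $\mu$ is a filter and $J$ is small enough in terms of $p,k,\mu$, then
\begin{eqnarray*}
\sum_{A\in\cA}\|[A^\mu,X]\|_2^2 \ \ge \ \frac{m_\mu^2}{4}\,\cE(X), & \textrm{ where } & m_\mu \ := \ \min_{|\nu|\le\log(1/p)}|\hat\mu(\nu)|.
\end{eqnarray*}
\end{lemma}
\begin{proof}
Fix $X$. For a linear map $\Theta$ on $\cM$, consider the seminorm $N(\Theta):=(\sum_{A\in\cA}\|[\Theta A,X]\|_2^2)^{1/2}$. Since $\alpha_t$ is an automorphism that preserves $\|\cdot\|_2$, we have $N(\alpha_t)^2=\cE(\alpha_{-t}X)$. Let $\alpha_t^0$ be defined like $\alpha_t$, with $H^0$ in place of $H$. It maps each $\cA_i$ to another admissible basis, so $N(\alpha_t^0)^2=\cE(X)$. Duhamel's formula gives
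\begin{eqnarray*}
\alpha_tA-\alpha_t^0A & = & i\int_0^t\alpha_s\left([W,\alpha^0_{t-s}A]\right)ds.
\end{eqnarray*}
Applying Lemmas \ref{lm:local}(iii) and \ref{lm:gradient} to $\alpha_{-s}X$, we deduce that $N(\alpha_t-\alpha_t^0)\le CJ|\int_0^tN(\alpha_s)\,ds|$. By Gr\"onwall's lemma,
\begin{eqnarray}
\label{gronwall}
N(\alpha_t-\alpha_t^0) & \le & \left(e^{CJ|t|}-1\right)\cE(X)^{1/2},
\end{eqnarray}
and the first claim follows. On the matrices of a given site, the map $\int\alpha_t^0\mu(dt)$ is normal for $\langle\cdot,\cdot\rangle$, with eigenvalues of the form $\hat\mu(\nu)$, $|\nu|\le\log(1/p)$. Its seminorm is thus at least $m_\mu\cE(X)^{1/2}$. In view of (\ref{gronwall}), the second claim holds as soon as $\int(e^{CJ|t|}-1)|\mu|(dt)\le m_\mu/2$.
\end{proof}

\subsection{Comparing Dirichlet forms (Proposition \ref{pr:dirichlet})}
The argument is a Bochner-type computation, in the spirit of \cite{BCDP}. We view $(\cM,\langle\cdot,\cdot\rangle)$ as a tensor product of $n$ Hilbert spaces of dimension $q^2$. Left or right multiplication by a matrix supported on $T$ acts only on the factors in $T$. By Lemma \ref{lm:local}(ii), for $A\in\cA_i$ we may thus write
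\begin{eqnarray}
\label{expansion}
\delta_A & = & \delta_A^0+\sum_T\delta_{A,T}.
\end{eqnarray}
Here $\delta_A^0$ is defined like $\delta_A$ with $\sigma_i$ in place of $\sigma$. It has norm at most $C$, it acts only on the factor $i$, and it annihilates $\sigma_i^{1/2}$. The operator $\delta_{A,T}$ acts only on the factors in $T$, and
\begin{eqnarray}
\label{sums}
\max_{A\in\cA}\sum_T|T|\,\|\delta_{A,T}\| \ \le \ CJ, & & \max_{j\in V}\sum_{A\in\cA}\sum_{T\ni j}\|\delta_{A,T}\| \ \le \ CJ.
\end{eqnarray}
Our first observation is that regularizing at $i$ removes the energy located at $i$, up to a small error.
\begin{lemma}\label{lm:reset}
For all $\varphi\in\cM$, we have $\sum_{x,y}\cE(R_i^{xy}\varphi)\le\langle\varphi,(K-K_i)\varphi\rangle+CJ|\varphi|^2$.
\end{lemma}
\begin{proof}
The left-hand side equals $\langle\varphi,\cT(K)\varphi\rangle$, where $\cT(O):=\sum_{x,y}(R_i^{xy})^\dagger OR_i^{xy}$. The map $\cT$ is unital and completely positive, hence contractive, and it fixes every operator that acts trivially on the factor $i$. For $A\in\cA_i$ we have $\delta_A^0R_i^{xy}=0$, so $\|\cT(K_i)\|\le CJ$.

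For $j\ne i$, deleting from (\ref{expansion}) the terms with $T\ni i$ turns $K_j$ into an operator fixed by $\cT$. Consequently,
\begin{eqnarray*}
\|\cT(K_j)-K_j\| & \le & C\sum_{B\in\cA_j}\sum_{T\ni i}\|\delta_{B,T}\|.
\end{eqnarray*}
By (\ref{sums}), the sum of these errors over $j\ne i$ is at most $CJ$.
\end{proof}
\begin{lemma}\label{lm:bochner}
For all $\psi\in\cM$,
\begin{eqnarray*}
\sum_{i\in V}\sum_{A\in\cA_i}\langle\delta_A\psi,(K-K_i)\delta_A\psi\rangle & \le & |K\psi|^2-\sum_{i\in V}|K_i\psi|^2+CJ\cE(\psi).
\end{eqnarray*}
\end{lemma}
\begin{proof}
For $i\ne j$, let $\varepsilon_{ij}:=\sum_{A\in\cA_i,B\in\cA_j}\|[\delta_B^\dagger,\delta_A]\|$. Taking adjoints shows that $\varepsilon_{ij}=\varepsilon_{ji}$. When we insert (\ref{expansion}), only pairs of terms with overlapping supports contribute. Hence, for each $i$,
\begin{eqnarray*}
\sum_{j\ne i}\varepsilon_{ij} & \le & C\sum_{B\in\cA}\sum_{T'\ni i}\|\delta_{B,T'}\|+C\sum_{A\in\cA_i}\sum_T\|\delta_{A,T}\|\sum_{\ell\in T}\Big(1+\sum_{B\in\cA}\sum_{T'\ni\ell}\|\delta_{B,T'}\|\Big),
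\end{eqnarray*}
which is at most $CJ$ by (\ref{sums}). If $A\in\cA_i$ and $B\in\cA_j$, then $A$ and $B$ commute, and so do $\delta_A$ and $\delta_B$. Thus $K_j\delta_A=\delta_AK_j+\sum_{B\in\cA_j}[\delta_B^\dagger,\delta_A]\delta_B$, and
\begin{eqnarray*}
\sum_{A\in\cA_i}\langle\delta_A\psi,K_j\delta_A\psi\rangle & \le & \Rea\langle K_i\psi,K_j\psi\rangle+\varepsilon_{ij}\,\frac{\cE_i(\psi)+\cE_j(\psi)}{2}.
\end{eqnarray*}
Summing over all pairs $i\ne j$ concludes the proof.
\end{proof}
Finally, since $\cE_i(E_iX)=0$, the second bound in (\ref{single}) shows that the squared distance from $\psi$ to $\ker K_i$ is at most $C\cE_i(\psi)$. The non-zero eigenvalues of $K_i$ are therefore at least $c$, so that $|K_i\psi|^2\ge c\,\cE_i(\psi)$. For $J$ small enough, this and Lemmas \ref{lm:reset} and \ref{lm:bochner} prove Proposition \ref{pr:dirichlet}.

\subsection{Comparing entropies (Proposition \ref{pr:entropy})}
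We treat the two terms of (\ref{ent}) separately. The decomposition into blocks $\varphi_{xy}$ is also at the heart of the known proofs for product states \cite{MO,King,BDR}.

The function $\rho\mapsto-\tr\rho\log(\rho/\tr\rho)$ is concave and homogeneous of degree one, hence super-additive. Its value at $\varphi\varphi^*$ and at $\varphi^*\varphi$ is $\cS(\varphi)$. Let $\Pi_x:=e_{xx}\otimes I$. Applying super-additivity to the identities
\begin{eqnarray*}
\varphi\varphi^*=\sum_y(\varphi\Pi_y)(\varphi\Pi_y)^* & \textrm{ and } & (\varphi\Pi_y)^*(\varphi\Pi_y)=\sum_x(\Pi_x\varphi\Pi_y)^*(\Pi_x\varphi\Pi_y),
\end{eqnarray*}
we obtain $\sum_{x,y}\cS(\varphi_{xy})\le\cS(\varphi)$. The von Neumann entropy of $\sigma_i$ is $\tr(\sigma_iH_i)$, so
\begin{eqnarray}
\label{S}
\sum_{x,y}\cS(R_i^{xy}\varphi)-\cS(\varphi) & \le & \tr(\sigma_iH_i)\,|\varphi|^2.
\end{eqnarray}
The terms of $H$ that do not involve the site $i$ contribute equally to $\langle\varphi,\cH\varphi\rangle$ and to $\sum_{x,y}\langle R_i^{xy}\varphi,\cH R_i^{xy}\varphi\rangle$. The term $H_i$ contributes at most $\log(1/p)|\varphi|^2$ to the former, and exactly $\tr(\sigma_iH_i)|\varphi|^2$ to the latter. The remaining terms have total norm at most $J$. Thus,
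\begin{eqnarray}
\label{H}
\langle\varphi,\cH\varphi\rangle-\sum_{x,y}\langle R_i^{xy}\varphi,\cH R_i^{xy}\varphi\rangle & \le & \left(\log\frac1p-\tr(\sigma_iH_i)+2J\right)|\varphi|^2.
\end{eqnarray}
Adding (\ref{S}) and (\ref{H}) gives Proposition \ref{pr:entropy}.

\subsection{Restoring the chain rule (Proposition \ref{pr:chain})}
We will think of the eigenvalues of $\psi$ as the values of a function, and of the entries of $\delta_A\psi$ as its increments along edges. The plan is to replace the function on each edge by the larger of its two values, a one-step version of the envelope in \cite{STY,TY}. The following lemma shows that this has a bounded cost in entropy, whatever the number of edges.
\begin{lemma}[Cost of the envelope]\label{lm:envelope}
For any $N\times N$ matrix $\Phi$ and any $w_1,\ldots,w_N>0$,
\begin{eqnarray*}
\sum_{x,y}|\Phi_{xy}|^2\log\max(w_x,w_y) & \le & -\cS(\Phi)+|\Phi|^2\log\Big(2\sum_xw_x\Big).
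\end{eqnarray*}
\end{lemma}
\begin{proof}
We may assume that $w_1\ge\dots\ge w_N$. Let $s_1\ge s_2\ge\dots$ be the singular values of $\Phi$, completed by zeros. Let $\Phi_m$ be obtained from $\Phi$ by keeping only the entries with $\min(x,y)\le m$. This matrix has rank at most $2m$, so von Neumann's trace inequality gives
\begin{eqnarray*}
|\Phi_m|^2 \ = \ \langle\Phi_m,\Phi\rangle & \le & |\Phi_m|\Big(\sum_{z\le2m}s_z^2\Big)^{1/2}.
\end{eqnarray*}
Thus $|\Phi_m|^2\le\sum_{z\le2m}s_z^2$, with equality for $m=N$. By summation by parts, the left-hand side of the claim is at most $\sum_zs_z^2\log w^\star_z$, where $w^\star_z:=w_{\lceil z/2\rceil}$. The non-negativity of relative entropy bounds this by $-\cS(\Phi)+|\Phi|^2\log\sum_zw_z^\star$. Finally, $\sum_zw_z^\star\le2\sum_xw_x$.
\end{proof}
Now fix $A\in\cA$ and $\psi$ with $|\psi|=1$. By continuity, we may assume that $\psi$ is invertible. To diagonalize it, we pass to its Hermitian dilation $\Psi$. Letting $\cM$ act diagonally on the two blocks, we have
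\begin{eqnarray*}
\Psi:=\begin{pmatrix}0&\psi\\ \psi^*&0\end{pmatrix},\qquad G(\Psi)=\begin{pmatrix}0&G(\psi)\\ G(\psi)^*&0\end{pmatrix},\qquad \delta_B\Psi=\begin{pmatrix}0&\delta_B\psi\\ -(\delta_B\psi)^*&0\end{pmatrix},
\end{eqnarray*}
for every Hermitian $B\in\cM$. Set $\varphi:=\delta_A\psi$ and $\Phi:=\delta_A\Psi$. From now on, matrix entries refer to an orthonormal eigenbasis of $\Psi$. The eigenvalues $(\lambda_x)$ are non-zero and satisfy $\sum_x\lambda_x^2=2$.
\begin{lemma}\label{lm:remainder}
We have $\delta_AG(\Psi)=\cH\Phi+\Lambda+\Delta$, where $\Lambda_{xy}:=\Phi_{xy}\log\max(\lambda_x^2,\lambda_y^2)$ and
\begin{eqnarray*}
|\Delta|^2 \ \le \ C\int_\dR e^{-2|t|}\,\big|\delta_{\alpha_t(\tilde A)}\psi\big|^2dt, & & \tilde A \ := \ 4A+[H,[H,A]].
\end{eqnarray*}
\end{lemma}
\begin{proof}
Decompose $A$ as a finite sum $\sum_\nu A_\nu$ with $[H,A_\nu]=\nu A_\nu$. Fix $x,y$ and set
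\begin{eqnarray*}
a_\nu:=e^{-\nu/4}\lambda_y,\qquad b_\nu:=e^{\nu/4}\lambda_x,\qquad d_\nu:=(A_\nu)_{xy}(a_\nu-b_\nu).
\end{eqnarray*}
Since $\sigma^{1/4}A_\nu\sigma^{-1/4}=e^{-\nu/4}A_\nu$, we have $(\delta_{A_\nu}\Psi)_{xy}=d_\nu$. Hence
\begin{eqnarray}
\label{entries}
\Phi_{xy} \ = \ \sum_\nu d_\nu & \textrm{ and } & \big(\delta_{\alpha_t(\tilde A)}\Psi\big)_{xy} \ = \ \sum_\nu(4+\nu^2)e^{i\nu t}d_\nu.
\end{eqnarray}
In the same way,
\begin{eqnarray*}
\left(\delta_A(\Psi\log\Psi^2)\right)_{xy} & = & \sum_\nu(A_\nu)_{xy}\left(a_\nu\log\lambda_y^2-b_\nu\log\lambda_x^2\right),\\
\left(\delta_A\cH\Psi-\cH\delta_A\Psi\right)_{xy} & = & -\sum_\nu(A_\nu)_{xy}\,\frac\nu2\,(a_\nu+b_\nu).
\end{eqnarray*}
These two lines add up to $\sum_\nu(A_\nu)_{xy}(a_\nu\log a_\nu^2-b_\nu\log b_\nu^2)$. Now, for non-zero reals $a,b$,
\begin{eqnarray*}
a\log a^2-b\log b^2 & = & (a-b)\left(\log|ab|+g\left(\log|a/b|\right)\right),
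\end{eqnarray*}
where $g(s):=s\coth(s/2)$ if $ab>0$, and $g(s):=s\tanh(s/2)$ if $ab<0$. Writing $u:=\log|\lambda_y/\lambda_x|$, we have $a_\nu b_\nu=\lambda_x\lambda_y$ and $\log|a_\nu/b_\nu|=u-\nu/2$. Moreover, $\log|\lambda_x\lambda_y|+|u|=\log\max(\lambda_x^2,\lambda_y^2)$. The claimed decomposition therefore holds with
\begin{eqnarray*}
\Delta_{xy} \ = \ \sum_\nu M(\nu)d_\nu, & \textrm{ where } & M(\nu) \ := \ g(u-\nu/2)-|u|.
\end{eqnarray*}
In both cases, $g$ is holomorphic with bounded derivative on the strip $|\mathrm{Im}\,s|\le1$, and $\big|g(u)-|u|\big|\le2$ for real $u$. Consequently, on the strip $|\mathrm{Im}\,\nu|\le1$, the function $M(\nu)/(4+\nu^2)$ is holomorphic and bounded by $C/(1+|\nu|)$, uniformly in $u$. By the Paley--Wiener theorem, there is a function $\kappa$, depending on $x,y$, such that for all real $\nu$,
\begin{eqnarray*}
M(\nu) \ = \ (4+\nu^2)\int_\dR\kappa(t)e^{i\nu t}dt, & \textrm{ with } & \int_\dR|\kappa(t)|^2e^{2|t|}dt \ \le \ C.
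\end{eqnarray*}
Using (\ref{entries}) and Cauchy--Schwarz, we obtain
\begin{eqnarray*}
|\Delta_{xy}|^2 \ = \ \left|\int_\dR\kappa(t)\big(\delta_{\alpha_t(\tilde A)}\Psi\big)_{xy}dt\right|^2 & \le & C\int_\dR e^{-2|t|}\Big|\big(\delta_{\alpha_t(\tilde A)}\Psi\big)_{xy}\Big|^2dt.
\end{eqnarray*}
It remains to sum over $x,y$, noting that $\alpha_t(\tilde A)$ is Hermitian.
\end{proof}
We can now prove Proposition \ref{pr:chain}. From the block structure, $\langle\Phi,\delta_AG(\Psi)\rangle=2\Rea\langle\varphi,\delta_AG(\psi)\rangle$ and $\langle\Phi,\cH\Phi\rangle=2\langle\varphi,\cH\varphi\rangle$. The singular values of $\Phi$ are those of $\varphi$ repeated twice, so $|\Phi|^2=2|\varphi|^2$ and $\cS(\Phi)=2\cS(\varphi)+2|\varphi|^2\log2$. Lemma \ref{lm:remainder}, together with Lemma \ref{lm:envelope} applied to $w_x=\lambda_x^2$, thus yields
\begin{eqnarray*}
\Rea\langle\varphi,\delta_AG(\psi)\rangle & \le & \Ent(\varphi)+|\varphi|^2\log2+\frac{|\Phi||\Delta|}{2}\\
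& \le & \Ent(\varphi)+2|\varphi|^2+C\int_\dR e^{-2|t|}\big\|[\tilde A,\alpha_{-t}X]\big\|_2^2\,dt.
\end{eqnarray*}
We sum this over $A\in\cA$. By Lemmas \ref{lm:local}(iii), \ref{lm:gradient} and \ref{lm:time},
\begin{eqnarray*}
\sum_{A\in\cA}\big\|[\tilde A,\alpha_{-t}X]\big\|_2^2 \ \le & C\cE(\alpha_{-t}X) & \le \ Ce^{|t|}\cE(X),
\end{eqnarray*}
for $J$ small enough. The error terms therefore add up to at most $C\cE(\psi)$. This establishes Proposition \ref{pr:chain} and completes the proof of Theorem \ref{th:main}.

\end{document}
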